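\documentclass[11pt,reqno]{amsart}

\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

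\DeclareMathOperator{\udimm}{\overline{dim}_M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Local times of Gaussian processes without local nondeterminism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider Gaussian processes whose increments have variance comparable to $|t-s|^{2H}$, with no other assumption on the covariance. We prove that all such processes have a continuous local time if and only if $H\le\frac12$. For $H>\frac12$, they all have a local time in $L^p$ if and only if $p\le 2H/(2H-1)$, and the best bound for the upper Minkowski dimension of all their level sets is $\frac12$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A function which oscillates wildly cannot stay near any one value for long, so one expects the time it spends at different levels to be evenly distributed. Local times make this precise. The \emph{occupation measure} of a continuous process $X=(X_t)_{t\in[0,1]}$ on an interval $I\subset[0,1]$ is
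\begin{equation*}
  \mu_I(A)=|\{t\in I\colon X_t\in A\}|,
\end{equation*}
where $|\cdot|$ is the Lebesgue measure. Its density $L_I$, when it exists, is the \emph{local time} of $X$ on $I$. We omit the subscript if $I=[0,1]$, and we call the local time \emph{jointly continuous} if $(t,y)\mapsto L_{[0,t]}(y)$ can be chosen continuous. A continuous local time controls all level sets of the path simultaneously; see the survey of Geman and Horowitz \cite{GH}. We ask how much regularity of the local time is forced by the size of the increments alone.

\begin{definition}
  Let $0<H<1$. A centred real Gaussian process $X=(X_t)_{t\in[0,1]}$ has \emph{index $H$} if there are constants $c,C>0$ such that
  \begin{equation*}
    c|t-s|^{2H}\le\E(X_t-X_s)^2\le C|t-s|^{2H}
  \end{equation*}
  for all $s,t\in[0,1]$.
\end{definition}

We always use the continuous version of $X$, whose paths are H\"older continuous of every order below $H$. The basic example is fractional Brownian motion. The definition gives $\E|\hat\mu(\xi)|^2\le C|\xi|^{-1/H}$, and this leads to the following classical result of Berman \cite{Berman1969a,Berman1969b}; see also Kahane \cite{Kahane}.

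\begin{theorem}[Berman]\label{thm:berman}
  If $X$ has index $H$, then almost surely
  \begin{equation*}
    \int_\R|\xi|^\gamma|\hat\mu(\xi)|^2\dd\xi<\infty
  \end{equation*}
  for all $0\le\gamma<1/H-1$.
\end{theorem}

By the Sobolev embedding theorem, the local time is therefore continuous if $H<\frac12$. It belongs to $L^p$ for all finite $p$ if $H=\frac12$, and for $p<2H/(2H-1)$ if $H>\frac12$.

To go further, Berman \cite{Berman1973} introduced \emph{local nondeterminism}. This condition requires in particular that for every $m\in\N$ there is $c_m>0$ such that
\begin{equation}\label{eq:lnd}
  \Var\Bigl(\sum_{j=1}^m u_j(X_{t_j}-X_{t_{j-1}})\Bigr)\ge c_m\sum_{j=1}^m u_j^2\Var(X_{t_j}-X_{t_{j-1}})
\end{equation}
for all $u_j\in\R$ and all sufficiently close times $t_0<\dots<t_m$. It gives access to the higher moments of the local time. The following theorem is due to Berman \cite{Berman1973} and Pitt \cite{Pitt}.

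\begin{theorem}[Berman, Pitt]\label{thm:pitt}
  If $X$ has index $H$ and is locally nondeterministic, then almost surely it has a jointly continuous local time.
\end{theorem}

Conditions of this kind have been the standard hypothesis ever since; see Cuzick and DuPreez \cite{CD}, Xiao \cite{Xiao1997,Xiao2009}, and Sottinen, S\"onmez, and Viitasaari \cite[Proposition 2.12]{SSV}. They do not follow from the index. For example, if $\Phi\colon[0,1]\to\R^d$ is a curve with $|\Phi(t)-\Phi(s)|$ comparable to $|t-s|^H$ and $g$ is a standard Gaussian vector, then $\langle g,\Phi(t)\rangle$ has index $H$ but violates \eqref{eq:lnd} for $m>d$. Random linear functionals of such curves were used by Anttila, B\'ar\'any, and K\"aenm\"aki \cite{ABK} to study prevalent H\"older functions.

This leaves the question of whether local nondeterminism can be removed from Theorem~\ref{thm:pitt}. To our knowledge, the answer was not known for any $H\ge\frac12$. Our main result answers the question for every $H$, and determines the optimal integrability of the local time when the answer is negative. We write $\udimm$ for the upper Minkowski dimension.

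\begin{theorem}[Main Theorem]\label{thm:main}
  Let $0<H<1$, and write $p_H=2H/(2H-1)$ if $H>\frac12$.
  \begin{enumerate}
    \item\label{it:main1} If $H\le\frac12$, then every Gaussian process of index $H$ almost surely has a jointly H\"older continuous local time.
    \item\label{it:main2} If $H>\frac12$, then for every Gaussian process $X$ of index $H$ there is $\eps>0$ such that, almost surely, $L\in L^{p_H+\eps}(\R)$ and $\udimm(X^{-1}(\{y\}))\le\frac12-\eps$ for all $y\in\R$.
    \item\label{it:main3} If $H>\frac12$, then for every $\eps>0$ there is a Gaussian process $X$ of index $H$ such that, almost surely, for every non-degenerate interval $I\subset[0,1]$ we have $L_I\notin L^{p_H+\eps}(\R)$ and $\udimm(I\cap X^{-1}(\{y\}))\ge\frac12-\eps$ for a comeagre set of $y\in X(I)$.
  \end{enumerate}
\end{theorem}

The range $H<\frac12$ of the first claim is classical. The new case $H=\frac12$ says that every Gaussian process whose increments are comparable to those of Brownian motion has a continuous local time. The third claim shows that this fails for every larger index: the local time can be unbounded on every time interval, and some level sets can have dimension larger than the expected $1-H$. After adding an independent standard Gaussian variable, these examples also satisfy the two-point condition $\Var(X_t\mid X_s)\ge c|t-s|^{2H}$ of \cite{Xiao2009}, so that condition is not sufficient either.

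\subsection{A weak form of nondeterminism}
The first two claims follow from a more general criterion. Local nondeterminism asks that every finite set of times be non-degenerate. We ask only that every large set of times contain a few which are.

\begin{definition}\label{def:nd}
  Let $\theta>0$. A Gaussian process $X$ of index $H$ is \emph{nondeterministic of order $\theta$} if there are $m\in\N$ and $c>0$ such that, for every $r>0$, every non-empty $r$-separated set $T\subset[0,1]$ contains points $t_0,\dots,t_a$ with $0\le a\le m$ and
  \begin{equation*}
    \bigl(\det\Cov(X_{t_1}-X_{t_0},\dots,X_{t_a}-X_{t_0})\bigr)^{1/2}\ge c(\#T)^\theta r^{aH}.
  \end{equation*}
  For $a=0$ the determinant is interpreted as $1$.
\end{definition}

\begin{theorem}\label{thm:general}
  Let $X$ be a Gaussian process of index $H$ which is nondeterministic of order $\theta$. Then, almost surely, for every
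  \begin{equation*}
    0\le s<\min\Bigl\{1,\frac{\theta}{H(1+\theta)}\Bigr\}
  \end{equation*}
  there is $C<\infty$ such that $\mu([y-w,y+w])\le Cw^s$ for all $y\in\R$ and $w>0$. If $\theta>H/(1-H)$, then almost surely $X$ has a jointly H\"older continuous local time.
\end{theorem}

If \eqref{eq:lnd} holds for a single $m$, then $X$ is nondeterministic of order $mH$: when $T$ is large, choose $m+1$ nearby points of $T$ whose gaps are at least a constant times $r\#T$. Thus Theorem~\ref{thm:general} contains Theorem~\ref{thm:pitt}, and needs \eqref{eq:lnd} for only one $m>1/(1-H)$. We show in Proposition~\ref{prop:order} that \emph{every} process of index $H$ is nondeterministic of some order $\theta>1$. This strict inequality gives the endpoint cases of Theorem~\ref{thm:main}.

The proof of Theorem~\ref{thm:general} does not use moments of the local time. We split an oscillatory integral along the path into pieces and show that, at each scale, either the triangle inequality loses a definite factor or an unlikely event occurs. The idea of gaining from the triangle inequality at many scales is due to Dolgopyat \cite{Dolgopyat}; see also Dyatlov and Jin \cite{DJ}. We also use a maximal function in the style of Peetre \cite{Peetre}. Definition~\ref{def:nd} is related to Oberlin's affine dimension \cite{Oberlin}.

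\section{Preliminaries}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. In almost sure statements the constant may be random. If $N_r(A)$ is the largest cardinality of an $r$-separated subset of a bounded set $A$, then
\begin{equation*}
  \udimm(A)=\limsup_{r\downarrow0}\frac{\log N_r(A)}{-\log r}.
\end{equation*}
We pass from occupation measures to level sets with the following form of \cite[Lemma 3.1]{ABK}.

\begin{lemma}\label{lem:level}
  Suppose that a path $X$ is $\gamma$-H\"older on an interval $I$ and that $\mu_I([y-w,y+w])\lesssim w^s$ for all $w>0$. Then $\udimm(I\cap X^{-1}(\{y\}))\le1-\gamma s$.
\end{lemma}

\begin{proof}
  Write $A=I\cap X^{-1}(\{y\})$. The $r$-neighbourhood of $A$ in $I$ is mapped into $[y-Cr^\gamma,y+Cr^\gamma]$. Hence $rN_r(A)\lesssim r^{\gamma s}$ for small $r$.
\end{proof}

\subsection{Gaussian shifts}
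Let $\cH$ be the closed linear span of the random variables $X_t$ in $L^2(\Prob)$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. In the proofs of the positive results we multiply $X$ by a constant so that
\begin{equation}\label{eq:index}
  c_0|t-s|^H\le\|X_t-X_s\|\le|t-s|^H.
\end{equation}
The Cameron--Martin theorem \cite[Chapter 14]{Janson} states that, for $h\in\cH$ and a non-negative measurable functional $\Psi$ on $C([0,1])$,
\begin{equation*}
  \E\Psi(X+\langle h,X_\cdot\rangle)=\E\bigl(e^{h-\|h\|^2/2}\Psi(X)\bigr).
\end{equation*}
Since $(e^h+e^{-h})e^{-1/2}\ge1$, it follows that if $\|h\|\le1$, then
\begin{equation}\label{eq:cm}
  \E\Psi(X)\le\E\Psi(X+\langle h,X_\cdot\rangle)+\E\Psi(X-\langle h,X_\cdot\rangle).
\end{equation}

\subsection{Functions with narrow spectrum}
We use the convention $\hat f(\xi)=\int f(u)e^{-i\xi u}\dd u$. A point $x\in\R^2$ is an \emph{$\eta$-peak} of a function $G\colon\R^2\to\R$ if $G(x)\ne0$ and
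\begin{equation*}
  |G(x+(u,v))|\le\exp\bigl(\eta+\eta\sqrt{|u|+|v|}\bigr)|G(x)|
\end{equation*}
for all $u,v\in\R$. The next lemma says that if $G$ oscillates in $u$ with nearly constant frequency, then its peaks are non-degenerate in that variable.

\begin{lemma}\label{lem:peak}
  There are absolute constants $0<\beta<\frac12$, $0<c_1<1$, and $C_1>0$ with the following property. Let $G\colon\R^2\to\R$ be the Fourier transform of a finite complex measure supported in
  \begin{equation*}
    \{(\xi_1,\xi_2)\colon 1-\beta\le|\xi_1|\le1+\beta,\ |\xi_2|\le2\}.
  \end{equation*}
  If $0<\eta\le c_1$, $|u_1|+|v_1|\le c_1$, and both $(0,0)$ and $(u_1,v_1)$ are $\eta$-peaks of $G$, then
  \begin{equation*}
    |u_1|\le C_1(|v_1|+\sqrt\eta).
  \end{equation*}
\end{lemma}

\begin{proof}
  Fix a real even function $k$ such that $\hat k=1$ on $[-1,1]$, $\hat k=0$ outside $[-2,2]$, and $|k^{(j)}(u)|\lesssim\exp(-|u|^{2/3})$ for $0\le j\le3$. It suffices to take for $\hat k$ a cutoff function in a Gevrey class of order less than $\frac32$; see \cite[\S1.3--1.4]{Hormander}. All implicit constants in this proof are absolute.

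  We may assume that $G(0,0)=1$. The function $G$ equals its convolution with $4k(2u)k(2v)$. Since the origin is a peak, the derivatives of $G$ of order at most three are therefore $O(1)$ on $[-1,1]^2$. As $G(u,0)\le1+O(\eta)$ for $|u|\le1$, Taylor's formula at $u=\pm\sqrt\eta$ gives $|\partial_uG(0,0)|\lesssim\sqrt\eta$. The same argument at the other peak gives
  \begin{equation*}
    |\partial_uG(u_1,v_1)|\lesssim\sqrt\eta\,|G(u_1,v_1)|\lesssim\sqrt\eta.
  \end{equation*}

  The function $G(\cdot,0)$ also equals its convolution with $K(u)=2\beta k(\beta u)\cos u$, and
  \begin{equation*}
    K''(u)+K(u)=2\beta^3k''(\beta u)\cos u-4\beta^2k'(\beta u)\sin u.
  \end{equation*}
  Hence, if $\eta\le\sqrt\beta$,
  \begin{equation*}
    |\partial_u^2G(0,0)+1|\le\int|K''(u)+K(u)|\,e^{\eta+\eta\sqrt{|u|}}\dd u\lesssim\beta.
  \end{equation*}
  Choose $\beta$ so that this gives $\partial_u^2G(0,0)\le-\frac34$. Then choose $c_1\le\sqrt\beta$ so that $\partial_u^2G\le-\frac12$ on $[-c_1,c_1]^2$. We obtain
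  \begin{equation*}
    \tfrac12|u_1|\le|\partial_uG(u_1,0)-\partial_uG(0,0)|\lesssim|v_1|+\sqrt\eta.\qedhere
  \end{equation*}
\end{proof}

With $\beta$ as in the lemma, fix a real even Schwartz function $\phi$ such that $\hat\phi=1$ on $[-1,1]$ and $\hat\phi=0$ outside $[-1-\beta,1+\beta]$. Write $\phi_w(u)=w^{-1}\phi(u/w)$, and similarly for other kernels, and set
\begin{equation*}
  \psi=\phi-\phi_{1+\beta},\qquad\cW=\{(1+\beta)^{-j}\colon j\ge1\}.
\end{equation*}
Then $\hat\psi$ is supported in $\{1-\beta\le|\xi|\le1+\beta\}$, and in the sense of distributions,
\begin{equation}\label{eq:lp}
  \mu_I=\mu_I*\phi+\sum_{w\in\cW}\mu_I*\psi_w.
\end{equation}
Let $M(w)=\sup_y\mu([y-w,y+w])$. The Fej\'er kernel $K$ with spectrum $[-1,1]$ is non-negative, is bounded below on $[-1,1]$, and satisfies $K_w=K_w*\phi_w$. Therefore, for $w\in\cW$,
\begin{equation}\label{eq:fejer}
  \frac{M(w)}{w}\lesssim\|\mu*\phi_w\|_\infty\lesssim1+\sum_{w'\in\cW,\ w'\ge w}\|\mu*\psi_{w'}\|_\infty.
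\end{equation}

\section{Proof of the main result}\label{sec:proof}

We first prove Theorem~\ref{thm:general}, then deduce the two positive claims of Theorem~\ref{thm:main}, and finally construct the examples.

\subsection{Proof of Theorem \ref*{thm:general}}
Throughout this subsection, $X$ satisfies \eqref{eq:index} and is nondeterministic of order $\theta$, the integer $m$ is as in Definition~\ref{def:nd}, and $q=1+\theta$. The trivial bound for the terms of \eqref{eq:lp} is $w\|\mu_I*\psi_w\|_\infty\lesssim M(w)$. Our task is to improve it by a small power.

\begin{proposition}\label{prop:key}
  For every $0<\alpha<\theta/(Hq)$ there is $0<\eps<1$ such that, almost surely,
  \begin{equation*}
    w\|\mu_{[0,t]}*\psi_w\|_\infty\lesssim w^{\eps\alpha}M(w)^{1-\eps}
  \end{equation*}
  for all $w\in\cW$ and $t\in[0,1]$.
\end{proposition}

The proof uses two large integers $b$ and $N>q$. We choose $b$ first and $N$ depending on $b$, and neither depends on $w$. Set
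\begin{equation*}
  \eta=b^{-2},\qquad\Lambda=(\theta\log b)^2.
\end{equation*}
We assume that $b$ is so large that $b^H\ge9$, $\Lambda\ge1$, and $(2b^H+10\Lambda)/b\le c_1$. Until the end of Lemma~\ref{lem:step}, the letter $C$ denotes constants which are independent of $b$, $N$, and $w$.

Fix $w\in\cW$ and put $Y=X/w$. Let $n\ge0$ be the largest integer with $b^{-nH}\ge w$. For $0\le k\le n$, let $\cD_k$ be the family of closed $b$-adic subintervals of $[0,1]$ of length $b^{-k}$. The \emph{children} of $J\in\cD_k$, where $k<n$, are the $b$ intervals of $\cD_{k+1}$ contained in $J$. For $I\in\cD_k$, let $t_I$ be its left endpoint and let $\rho_I=|I|^H/w\ge1$.

A \emph{shift} is a pair $z=(h_z,a_z)\in\cH\times\R$, which we also regard as the continuous function $z(t)=\langle h_z,Y_t\rangle+a_z$. By \eqref{eq:index}, the oscillation of $z$ on $I$ is at most $\rho_I\|h_z\|$. Define
\begin{equation*}
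  \|z\|_I=|z(t_I)|+\rho_I\|h_z\|,\qquad d_I(z)=\sqrt{b|z(t_I)|}+3\sqrt{b\rho_I\|h_z\|}.
\end{equation*}
Both quantities are symmetric and subadditive, and $\sup_I|z|\le\|z\|_I$. For $f\in C([0,1])$, define
\begin{equation*}
  S_I(f)=\int_I\psi(f(t))\dd t,\qquad V_I(f)=\int_I\Bigl(1+\frac{|f(t)|}{N}\Bigr)^{-2}\dd t,
\end{equation*}
and
\begin{equation*}
  F_I(f)=|S_I(f)|^NV_I(f)^{q-N},\qquad F_I^*(f)=\sup_zF_I(f+z)e^{-d_I(z)}.
\end{equation*}
Thus $F_I$ is $V_I^q$ multiplied by a high power of the ratio $|S_I|/V_I$, and this power penalises cancellation in $S_I$. Since $|S_I|\le CV_I$, both functionals are finite. The definitions give
\begin{equation}\label{eq:stable}
  F_I^*(f+z)\le e^{d_I(z)}F_I^*(f),\qquad V_I(f+z)\le\Bigl(1+\frac{\sup_I|z|}{N}\Bigr)^2V_I(f).
\end{equation}
We say that $f$ \emph{peaks on $I$} if $S_I(f)\ne0$ and
\begin{equation*}
  |S_I(f+z)|\le\exp\bigl(\eta+\eta\sqrt{\|z\|_I}\bigr)|S_I(f)|
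\end{equation*}
for all shifts $z$.

In the next three lemmas, $J\in\cD_k$ with $k<n$ is fixed and $I$ runs over its children. We write
\begin{equation*}
  \Sigma(f)=\sum_IF_I^*(f),\qquad\pi_I(f)=\frac{V_I(f)}{V_J(f)},\qquad\Ent(f)=-\sum_I\pi_I(f)\log\pi_I(f).
\end{equation*}
The first lemma shows that $F_J$ can exceed $\Sigma$ only if $f$ peaks on all children of non-negligible weight.

\begin{lemma}\label{lem:pointwise}
  If $N$ is large enough, then $F_J(f)\le2e^{\theta\Ent(f)}\Sigma(f)$ for all $f$. Moreover, if $F_J(f)>\Sigma(f)$, then $f$ peaks on every child $I$ with $\pi_I(f)\ge b^{-3}$.
\end{lemma}

\begin{proof}
  The triangle inequality $|S_J|\le\sum_I|S_I|$ can be written as
  \begin{equation}\label{eq:triangle}
    F_J^{1/N}\le\sum_IF_I^{1/N}\pi_I^{1-q/N}.
  \end{equation}
  By H\"older's inequality,
  \begin{equation*}
    F_J\le\Sigma\cdot\Bigl(\sum_I\pi_I^{1-\theta/(N-1)}\Bigr)^{N-1}.
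  \end{equation*}
  As $\sigma\downarrow0$, we have $\sum_I\pi_I^{1-\sigma}=1+\sigma\Ent+O_b(\sigma^2)$ uniformly over probability vectors of length $b$. This proves the first claim.

  Suppose that $F_J(f)>\Sigma(f)$ and $\pi_{I}(f)\ge b^{-3}$. By the first claim, $\Sigma(f)>0$. Put $\delta=b^{-2qb^3}$. If $F_{I}(f)<\delta\Sigma(f)$, then \eqref{eq:triangle} and the bound $\sum_{I'}\pi_{I'}^{1-q/N}\le b^{q/N}$ give
  \begin{equation*}
    \Bigl(\frac{F_J(f)}{\Sigma(f)}\Bigr)^{1/N}\le b^{q/N}-b^{-3}(1-\delta^{1/N})=1-\frac{q\log b}{N}+O_b(N^{-2}),
  \end{equation*}
  which is a contradiction for large $N$. Hence $F_I(f)\ge\delta\Sigma(f)$. In particular, $S_I(f)\ne0$ and $F_I(f+z)\le\delta^{-1}e^{d_I(z)}F_I(f)$ for all $z$. By \eqref{eq:stable},
  \begin{equation*}
    |S_I(f+z)|\le\delta^{-1/N}e^{d_I(z)/N}\Bigl(1+\frac{\|z\|_I}{N}\Bigr)^2|S_I(f)|.
  \end{equation*}
  Since $d_I(z)\le4\sqrt{b\|z\|_I}$ and $\log(1+x)\le\sqrt x$, the function $f$ peaks on $I$ when $N$ is large.
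\end{proof}

For a non-empty set $\cS$ of children, let $\cP_\cS$ be the set of those $f$ for which there is a shift $z$ with $\|z\|_J\le2\Lambda/b$ such that $f+z$ peaks on every $I\in\cS$. This set is analytic, and hence universally measurable. We next show that a small random shift is unlikely to land in it. This is the only place where Definition~\ref{def:nd} is used.

\begin{lemma}\label{lem:unlikely}
  For every non-empty set $\cS$ of children and every child $I_*$, there is a symmetrically distributed random shift $\zeta$ such that $\|h_\zeta\|\le1$, $d_{I_*}(\zeta)\le3$, $\sup_J|\zeta|\le1$, and
  \begin{equation*}
    \Prob(f+\zeta\in\cP_\cS)\le C\Lambda^m(\#\cS)^{-\theta}
  \end{equation*}
  for every fixed $f\in C([0,1])$.
\end{lemma}

\begin{proof}
  Let $r=|J|/b$ and $\rho=r^H/w$, so that $\rho_I=\rho$ for all children and $\rho_J=b^H\rho$. Definition~\ref{def:nd}, applied to $\{t_I\colon I\in\cS\}$, gives $I_0,\dots,I_a\in\cS$ with $a\le m$ such that the vectors
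  \begin{equation*}
    e_j=\rho^{-1}(Y_{t_{I_j}}-Y_{t_{I_0}})\in\cH,\qquad1\le j\le a,
  \end{equation*}
  span a parallelepiped of volume at least $c(\#\cS)^\theta$. If $a=0$, then $\#\cS\le C$ and we take $\zeta=0$. Otherwise, for $\xi$ in the unit ball of the span of $e_1,\dots,e_a$, define the shift
  \begin{equation*}
    \zeta_\xi(t)=\frac{\langle\xi,Y_t-Y_{t_{I_*}}\rangle}{b\rho},\qquad h_{\zeta_\xi}=\frac{\xi}{b\rho}.
  \end{equation*}
  Let $\zeta=\zeta_\xi$ with $\xi$ uniformly distributed in this ball. Then $\|h_\zeta\|\le1$, $d_{I_*}(\zeta)\le3$, and $\sup_J|\zeta|\le b^{H-1}$.

  Suppose that $f+\zeta_\xi$ and $f+\zeta_{\xi'}$ both belong to $\cP_\cS$, and let $z$ and $z'$ be the corresponding shifts. Put $g=f+\zeta_{\xi'}+z'$ and $D=\zeta_\xi-\zeta_{\xi'}+z-z'$. Fix $I\in\cS$. Both $g$ and $g+D$ peak on $I$, and the numbers $u_1=D(t_I)$ and $v_1=\rho\|h_D\|$ satisfy
  \begin{equation*}
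    |u_1|\le\frac{2b^H+4\Lambda}{b},\qquad v_1\le\frac{6\Lambda}{b}.
  \end{equation*}
  Write $D=u_1+v_1z_0$, where $z_0$ is a shift with $\|z_0\|_I\le1$, and consider
  \begin{equation*}
    G(u,v)=S_I(g+u+vz_0)=\frac1{2\pi}\int_I\int_\R\hat\psi(\omega)e^{i\omega(g(t)+u+vz_0(t))}\dd\omega\dd t.
  \end{equation*}
  Since $|z_0|\le1$ on $I$, the function $G$ has the spectrum required in Lemma~\ref{lem:peak}. The points $(0,0)$ and $(u_1,v_1)$ are $\eta$-peaks of $G$. As $\sqrt\eta=1/b$, the lemma gives $|u_1|\le C\Lambda/b$. Hence $|\zeta_\xi(t_I)-\zeta_{\xi'}(t_I)|\le C\Lambda/b$ for all $I\in\cS$. Subtracting the values at $I_j$ and $I_0$, we get
  \begin{equation*}
    |\langle\xi-\xi',e_j\rangle|\le C\Lambda,\qquad1\le j\le a.
  \end{equation*}
  The set of $\xi$ with $f+\zeta_\xi\in\cP_\cS$ therefore lies in a parallelepiped of volume at most $C\Lambda^a(\#\cS)^{-\theta}$.
\end{proof}

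For a non-negative functional $\Psi$, write
\begin{equation*}
  \cE(\Psi)=\E\int_\R\Psi(Y-y)\dd y.
\end{equation*}
This quantity is unchanged if a constant is added to the argument of $\Psi$. Thus \eqref{eq:cm} shows that, for every symmetrically distributed random shift $\zeta$ with $\|h_\zeta\|\le1$,
\begin{equation}\label{eq:average}
  \cE(\Psi)\le2\,\cE\bigl(\E_\zeta\Psi(\cdot+\zeta)\bigr),
\end{equation}
where $\E_\zeta$ is the expectation with respect to $\zeta$ alone.

\begin{lemma}\label{lem:step}
  If $b$ is large enough, and $N$ is large enough depending on $b$, then
  \begin{equation*}
    \cE(F_J^*)\le C\Lambda^m\sum_I\cE(F_I^*).
  \end{equation*}
\end{lemma}

\begin{proof}
  For a shift $z$, write $R(z)=b\rho_J\|h_z\|$, and let
  \begin{equation*}
    \tilde F(f)=\sup\bigl\{F_J(f+z)e^{-3\sqrt{R(z)}}\colon|z(t_J)|\le1/b\bigr\}.
  \end{equation*}
  Rounding $bz(t_J)$ towards zero, we see that $F_J^*(f)\le\sum_{j\in\Z}e^{-\sqrt{|j|}}\tilde F(f+j/b)$. Hence $\cE(F_J^*)\le C\cE(\tilde F)$.

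  We sort the functions $f$ according to which children have non-negligible weight. Let $\chi\colon[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,b^{-2}]$, and equal to $1$ on $[2b^{-2},1]$. For each set $\cS$ of children, put
  \begin{equation*}
    \chi_\cS(f)=\prod_{I\in\cS}\chi(\pi_I(f))\prod_{I\notin\cS}\bigl(1-\chi(\pi_I(f))\bigr).
  \end{equation*}
  Then $\sum_\cS\chi_\cS=1$ and $\chi_\emptyset=0$. If $\sup_J|z|\le1$, then \eqref{eq:stable} shows that $\pi_I(f+z)/\pi_I(f)$ lies between $(1+1/N)^{-4}$ and $(1+1/N)^4$. For such $z$ and large $N$, we therefore have
  \begin{equation}\label{eq:chi}
    \chi_\cS(f+z)\le\chi_\cS(f)+2^{-b}.
  \end{equation}
  If in addition $\chi_\cS(f)>0$, then
  \begin{equation}\label{eq:entropy}
    \pi_I(f+z)\ge b^{-3}\text{ for all }I\in\cS\qquad\text{and}\qquad\Ent(f+z)\le\log\#\cS+2.
  \end{equation}
  For the entropy bound, note that the children in $\cS$ contribute at most $\log\#\cS+1$. The others have weight at most $3b^{-2}$ each, and so contribute at most $1$ in total.

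  We claim that
  \begin{equation}\label{eq:pointwise}
    \tilde F\le C\Sigma\cdot\Bigl(1+\sum_{\cS\ne\emptyset}(\#\cS)^\theta\chi_\cS\mathbf 1_{\cP_\cS}\Bigr).
  \end{equation}
  Let $|z(t_J)|\le1/b$ and write $R=R(z)$. For every child $I$ we have $b|z(t_I)|\le1+R$ and $b\rho_I\|h_z\|\le R/9$. Thus $d_I(z)\le1+2\sqrt R$, and \eqref{eq:stable} gives
  \begin{equation*}
    \Sigma(f+z)e^{-3\sqrt R}\le e^{1-\sqrt R}\,\Sigma(f).
  \end{equation*}
  If $F_J(f+z)\le\Sigma(f+z)$, this shows that $F_J(f+z)e^{-3\sqrt R}\le C\Sigma(f)$. The same bound holds if $R\ge\Lambda$, because then $e^{-\sqrt R}\le b^{-\theta}$, while $F_J\le2b^\theta\Sigma$ by Lemma~\ref{lem:pointwise}. In the remaining case, $\|z\|_J\le2\Lambda/b\le1$ and $F_J(f+z)>\Sigma(f+z)$. For every $\cS$ with $\chi_\cS(f)>0$, Lemma~\ref{lem:pointwise} and \eqref{eq:entropy} then show that $f\in\cP_\cS$ and
  \begin{equation*}
    F_J(f+z)e^{-3\sqrt R}\le C(\#\cS)^\theta\Sigma(f).
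  \end{equation*}
  Averaging this with the weights $\chi_\cS(f)$ proves \eqref{eq:pointwise}.

  Finally, fix $\cS\ne\emptyset$ and a child $I_*$, and apply \eqref{eq:average} with the random shift of Lemma~\ref{lem:unlikely}. By \eqref{eq:stable} and \eqref{eq:chi},
  \begin{equation*}
    \cE\bigl(F_{I_*}^*\chi_\cS\mathbf 1_{\cP_\cS}\bigr)\le C\Lambda^m(\#\cS)^{-\theta}\,\cE\bigl(F_{I_*}^*\cdot(\chi_\cS+2^{-b})\bigr).
  \end{equation*}
  We multiply by $(\#\cS)^\theta$ and sum over $\cS$ and $I_*$. Since $\sum_\cS(\chi_\cS+2^{-b})\le2$, the lemma follows from \eqref{eq:pointwise}.
\end{proof}

The loss in Lemma~\ref{lem:step} is only a power of $\log b$, so the lemma can be iterated.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
  Choose $\delta>0$ with $(\theta-\delta)/H>q\alpha$. Fix $b$ so large that the factor $C\Lambda^m$ in Lemma~\ref{lem:step} is at most $b^\delta$, and then fix $N$. From now on, constants may depend on $b$ and $N$.

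  Since $F_I\lesssim V_I^q$ and $(1+\|z\|_I)^{2q}e^{-d_I(z)}$ is bounded, \eqref{eq:stable} gives $F_I^*\lesssim V_I^q\le|I|^\theta V_I$. Moreover, $\int V_I(Y-y)\dd y=2N|I|$. Hence $\sum_{I\in\cD_n}\cE(F_I^*)\lesssim b^{-n\theta}$, and Lemma~\ref{lem:step} yields
  \begin{equation*}
    \sum_{k=0}^n\sum_{I\in\cD_k}\cE(F_I^*)\lesssim b^{-n(\theta-\delta)}\lesssim w^{(\theta-\delta)/H}.
  \end{equation*}
  Since $F_I^*(Y-y')\ge e^{-\sqrt{b|y-y'|}}F_I(Y-y)$, we have $\sup_yF_I(Y-y)\lesssim\int F_I^*(Y-y')\dd y'$. By Markov's inequality and the Borel--Cantelli lemma, almost surely
  \begin{equation*}
    F_I(Y-y)\lesssim w^{q\alpha}
  \end{equation*}
  for all $w\in\cW$, $y\in\R$, and $I\in\cD_0\cup\dots\cup\cD_n$. As $V_I(Y-y)\lesssim M(w)$, this gives
  \begin{equation*}
    w\|\mu_I*\psi_w\|_\infty=\sup_y|S_I(Y-y)|\lesssim w^{\eps\alpha}M(w)^{1-\eps}
  \end{equation*}
  with $\eps=q/N$.

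  Every interval $[0,t]$ is a non-overlapping union of at most $b(n+1)$ such intervals and one interval $I'$ of length at most $b^{-n}$. For the latter,
  \begin{equation*}
    w\|\mu_{I'}*\psi_w\|_\infty\lesssim\min\{w^{1/H},M(w)\}\le w^{\eps\alpha}M(w)^{1-\eps}.
  \end{equation*}
  This proves the proposition up to the factor $n+1\lesssim\log(2/w)$. We remove that factor by running the argument with a slightly larger $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
  Fix $0<\alpha<\theta/(Hq)$ and a path for which Proposition~\ref{prop:key} holds. Let $s_0$ be the supremum of those $s\in[0,1]$ for which $M(w)\lesssim w^s$. For any such $s$, the proposition gives
  \begin{equation}\label{eq:boot}
    \|\mu_{[0,t]}*\psi_w\|_\infty\lesssim w^{\eps\alpha+(1-\eps)s-1}.
  \end{equation}
  By \eqref{eq:fejer}, it follows that $s_0\ge\min\{1,\eps\alpha+(1-\eps)s_0\}$, and hence $s_0\ge\min\{1,\alpha\}$. Letting $\alpha$ increase to $\theta/(Hq)$ along a sequence proves the first claim.

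  If $\theta>H/(1-H)$, then we may take $\alpha>1$, so that $s_0=1$. For $s$ close to $1$, the exponent in \eqref{eq:boot} is a positive number $\gamma$. The function $(t,y)\mapsto\mu_{[0,t]}*\psi_w(y)$ is then $O(w^\gamma)$, and its Lipschitz constant is $O(w^{-2})$. The series \eqref{eq:lp} with $I=[0,t]$ therefore converges uniformly to a H\"older continuous function of $(t,y)$.
\end{proof}

\subsection{Proof of Theorem \ref*{thm:main}(\ref*{it:main1}) and (\ref*{it:main2})}
By \eqref{eq:index}, the set $\Gamma=\{X_t\colon t\in[0,1]\}$ is a snowflake curve in $\cH$. It is well known that a snowflake cannot approximate a line segment; see Tyson and Wu \cite{TW}. We combine this fact with the usual covering argument for porous sets.

\begin{proposition}\label{prop:order}
  Every Gaussian process of index $H$ is nondeterministic of some order $\theta>1$.
\end{proposition}

\begin{proof}
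  We first show that there is $k\in\N$ such that every line segment of length $\ell>0$ in $\cH$ contains a point at distance more than $\ell/k$ from $\Gamma$. Divide the segment into $k$ equal parts, and suppose that the division points, including the endpoints, are within $\ell/k$ of $X_{s_0},\dots,X_{s_k}$. Then $c_0|s_i-s_{i-1}|^H\le3\ell/k$ for all $i$, and so
  \begin{equation*}
    (1-2/k)\ell\le\|X_{s_k}-X_{s_0}\|\le|s_k-s_0|^H\le3c_0^{-1}k^{H-1}\ell.
  \end{equation*}
  This is impossible for large $k$.

  Fix integers $m>1/H$ and $K\ge2k\sqrt m$. Choose $\kappa<1$ so that $m\kappa\ge1/H$ and $K^j-1\le K^{j\kappa}$ for $1\le j<m$. Let $P\subset\cH$ be an affine subspace of dimension at most $j<m$, and let $0<\ell'\le\ell$. We claim that the points of $\Gamma$ which lie in a given ball of radius $\ell$ and within distance $\ell'$ of $P$ can be covered by
  \begin{equation}\label{eq:cover}
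    O\bigl((\ell/\ell')^{j\kappa}\bigr)
  \end{equation}
  balls of radius $\ell'$.

  We may assume that $\dim P=j\ge1$. The projections of these points to $P$ lie in a cube of side $2\ell$ and within distance $\ell'$ of $\Gamma$. If a cube of side $\sigma\ge2k\ell'$ in $P$ is divided into $K^j$ equal cubes, then one of them is at distance more than $\sigma/(2k)\ge\ell'$ from $\Gamma$, and it can be discarded. Repeating this, we cover the projections by $O((\ell/\ell')^{j\kappa})$ cubes of side less than $2k\ell'$. By \eqref{eq:index}, the part of $\Gamma$ in a ball of radius $O(\ell')$ is covered by boundedly many balls of radius $\ell'$. This proves the claim.

  Now let $T\subset[0,1]$ be non-empty and $r$-separated. Pick $t_0\in T$. For $j=1,\dots,m$, pick $t_j\in T$ which maximises the distance $\ell_j$ from $X_{t_j}$ to the affine span of $X_{t_0},\dots,X_{t_{j-1}}$. Then $\ell_1\ge\dots\ge\ell_m$. Put $\ell_j'=\max\{\ell_j,r^H\}$. The set $\{X_t\colon t\in T\}$ lies in a ball of radius $\ell_1'$, and for each $j<m$ it lies within distance $\ell_{j+1}'$ of an affine subspace of dimension at most $j$. A ball of radius $\ell_m'$ contains $O((\ell_m'/r^H)^{1/H})$ of its points. Applying \eqref{eq:cover} for $j=1,\dots,m-1$, we obtain
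  \begin{equation*}
    \#T\lesssim\Bigl(\frac{\ell_m'}{r^H}\Bigr)^{m\kappa}\prod_{j=1}^{m-1}\Bigl(\frac{\ell_j'}{\ell_{j+1}'}\Bigr)^{j\kappa}=\prod_{j=1}^m\Bigl(\frac{\ell_j'}{r^H}\Bigr)^\kappa=\Bigl(\frac{\ell_1\cdots\ell_a}{r^{aH}}\Bigr)^\kappa,
  \end{equation*}
  where $a$ is the number of indices $j$ with $\ell_j>r^H$. The product $\ell_1\cdots\ell_a$ is the square root of the determinant in Definition~\ref{def:nd}, so we may take $\theta=1/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{it:main1} and \eqref{it:main2}]
  Let $\theta>1$ be given by Proposition~\ref{prop:order}. If $H\le\frac12$, then $\theta>H/(1-H)$, and Theorem~\ref{thm:general} gives the first claim.

  If $H>\frac12$, choose $s$ with
  \begin{equation*}
    \frac1{2H}<s<\min\Bigl\{1,\frac{\theta}{H(1+\theta)}\Bigr\}.
  \end{equation*}
  By Theorem~\ref{thm:general}, almost surely $M(w)\lesssim w^s$. By Lemma~\ref{lem:level}, every level set then has upper Minkowski dimension at most $1-Hs<\frac12$. Furthermore, $\|\mu*\psi_w\|_\infty\lesssim w^{s-1}$, and Theorem~\ref{thm:berman} gives $\|\mu*\psi_w\|_2^2\lesssim w^\gamma$ for all $\gamma<1/H-1$. Hence $\|\mu*\psi_w\|_p^p\lesssim w^{\gamma-(p-2)(1-s)}$ for $p\ge2$, and the series \eqref{eq:lp} converges in $L^p$ whenever
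  \begin{equation*}
    2\le p<2+\frac{1/H-1}{1-s}.
  \end{equation*}
  The right-hand side increases with $s$ and equals $p_H$ at $s=1/(2H)$, so it exceeds $p_H$.
\end{proof}

\subsection{Proof of Theorem \ref*{thm:main}(\ref*{it:main3})}
Fix $\frac12<H<1$. We first construct a process which, with small but not too small probability, crosses one level very often. We then insert many independent copies of it into every time interval. Let $b$ be a large integer, unrelated to the earlier one, and put
\begin{equation*}
  \lambda=b^{-H},\qquad A=\lfloor b^H/10\rfloor,\qquad B=\lfloor b^{1-H}/10\rfloor.
\end{equation*}
We assume that $B\ge2$, and note that $B\le A$. Constants in this subsection may depend on $b$.

\begin{lemma}\label{lem:block}
  There is a Gaussian process $Z$ of index $H$ such that, for every $k\ge1$, the following event $\Omega_k$ has probability $\gtrsim(B\lambda)^k$. There are $A^k$ intervals $[s,s']\subset[0,1]$, with endpoints in $b^{-k}\Z$ and mutual distances at least $2b^{-k}$, such that
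  \begin{equation*}
    Z_s\le-\lambda^k/2\qquad\text{and}\qquad Z_{s'}\ge\lambda^k/2.
  \end{equation*}
\end{lemma}

\begin{proof}
  To sequences of digits $i_l\in\{0,\dots,A-1\}$ and $j_l\in\{0,\dots,B-1\}$ we associate
  \begin{equation*}
    t=\sum_{l\ge1}2(i_lB+j_l)b^{-l},\qquad u=\sum_{l\ge1}2i_l\lambda^l,\qquad v=\sum_{l\ge1}2j_l\lambda^l.
  \end{equation*}
  These numbers lie in $[0,\frac12]$. If two sequences $(i_l,j_l)$ first differ at position $l$, then $|t-t'|\asymp b^{-l}$ and $|u-u'|+|v-v'|\asymp\lambda^l$. Let $E$ be the compact set consisting of all these numbers $t$ and the point $1$. Define $\Phi\colon E\to\R^2$ by
  \begin{equation*}
    \Phi(t)=(1+u,(1+u)v),\qquad\Phi(1)=(0,0).
  \end{equation*}
  Then $|\Phi(t)-\Phi(t')|\asymp|t-t'|^H$ on $E$. Extend $\Phi$ to an $H$-H\"older map on $[0,1]$ by linear interpolation.

  Let $U$ be a centred Gaussian process on $\R/\Z$ with $U_0=0$ and $\|U_x-U_{x'}\|\asymp\dist(x-x',\Z)^H$. One can take a planar fractional Brownian field restricted to a circle through the origin. Let $W=0$ on $E$. On each component $(a,a+\ell)$ of $[0,1]\setminus E$, let $W_t=\ell^HU_{(t-a)/\ell}$, using independent copies of $U$ for different components. With $D(t)=\dist(t,E)$, we have
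  \begin{equation*}
    \min\{|t-t'|,D(t)+D(t')\}^H\lesssim\|W_t-W_{t'}\|\lesssim|t-t'|^H.
  \end{equation*}
  Let $g=(g_1,g_2)$ be a standard Gaussian vector independent of $W$, and set $Z_t=g\cdot\Phi(t)+W_t$. Clearly $\|Z_t-Z_{t'}\|\lesssim|t-t'|^H$. If $D(t)+D(t')\le\delta|t-t'|$ for a small enough constant $\delta$, then comparison with the nearest points of $E$ gives $|\Phi(t)-\Phi(t')|\gtrsim|t-t'|^H$. Otherwise $\|W_t-W_{t'}\|\gtrsim|t-t'|^H$. Thus $Z$ has index $H$.

  On $E\setminus\{1\}$ we have $Z_t=(1+u)(g_1+g_2v)$. Consider the event that $1\le g_2\le2$ and
  \begin{equation*}
    -g_1/g_2\in[v+\tfrac12\lambda^k,v+\tfrac32\lambda^k]
  \end{equation*}
  for one of the $B^{k-1}$ numbers $v$ whose digits $j_l$ vanish for $l\ge k$. These intervals are disjoint and contained in $[0,1]$, so the event has probability $\gtrsim(B\lambda)^k$. Suppose that it occurs. For each of the $A^k$ numbers $u$ whose digits vanish for $l>k$, let $s$ be the time corresponding to $(u,v)$. Then $s'=s+2b^{-k}$ corresponds to $(u,v+2\lambda^k)$, so $Z_s\le-\lambda^k/2$ and $Z_{s'}\ge\lambda^k/2$. Distinct values of $s$ differ by a multiple of $2Bb^{-k}\ge4b^{-k}$, which gives the separation.
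\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{it:main3}]
  Let $p=p_H+\eps$, so that $1-H(1-1/p)<\frac12$. The number
  \begin{equation*}
    \Delta=\frac{\log A}{\log(2b/(B\lambda))}
  \end{equation*}
  tends to $\frac12$ as $b\to\infty$. Fix $b$ so that
  \begin{equation}\label{eq:delta}
    \Delta>\max\{\tfrac12-\eps,\,1-H(1-1/p)\}.
  \end{equation}

  Let $k_1<k_2<\cdots$ be a rapidly increasing sequence of integers with $k_n\ge n^2$. Let $r_n$ be the largest integer power of $2$ not exceeding $(B\lambda/2)^{k_n}$, and put $\ell_n=2^{-n-3}r_n$ and $\ell_0=1$. We require that $r_{n+1}\le\ell_n$, and impose one more growth condition below. Let $\cJ_0=\{[0,1)\}$ and
  \begin{equation*}
    \cJ_n=\{[jr_n,jr_n+\ell_n)\colon j\in\Z,\ 0\le j<1/r_n\},\qquad n\ge1.
  \end{equation*}
  For $J\in\cJ_n$, let $R_J$ be the set obtained by removing from $J$ all intervals of the later generations $\cJ_{n'}$, $n'>n$. The sets $R_J$ are pairwise disjoint, and $|R_J|\ge|J|/2$.

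  We claim that for every interval $I\subset[0,1]$ there is $J$ with $|R_J\cap I|\ge|I|/6$. Choose $n\ge0$ with $8\ell_{n+1}<|I|\le8\ell_n$. The generations after $n$ cover a part of $I$ of measure at most
  \begin{equation*}
    \sum_{n'>n}(2^{-n'-3}|I|+\ell_{n'})\le|I|/2.
  \end{equation*}
  This proves the claim if $n=0$. If $n\ge1$, then $|I|<r_n$, and all endpoints of intervals of generations at most $n$ lie in $r_n\Z\cup(\ell_n+r_n\Z)$. They therefore cut $I$ into at most three pieces. The uncovered part of each piece lies in a single set $R_J$, and the claim follows.

  Let $Z^J$ be independent copies of the process in Lemma~\ref{lem:block}, and define
  \begin{equation*}
    X_t=\sum_{n\ge0}\sum_{J\in\cJ_n}|R_J|^H\bigl(Z^J_{\sigma_J(t)}-Z^J_0\bigr),\qquad\sigma_J(t)=\frac{|R_J\cap[0,t]|}{|R_J|}.
  \end{equation*}
  Since $2H>1$, the series converges in $L^2(\Prob)$. By the claim,
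  \begin{equation*}
    \E(X_t-X_s)^2\asymp\sum_J|R_J\cap[s,t]|^{2H}\asymp|t-s|^{2H}.
  \end{equation*}
  Thus $X$ has index $H$, and we pass to its continuous version.

  Let $X^{>n}$ be the part of the series coming from the generations after $n$. Its variance at any time is $O(\ell_{n+1}^{2H-1})$. On an interval $J\in\cJ_n$, the terms of generation at most $n$ other than that of $J$ are constant. Hence there is a random number $y_J$ such that
  \begin{equation*}
    X_t=y_J+|R_J|^HZ^J_{\sigma_J(t)}+X_t^{>n},\qquad t\in\overline J.
  \end{equation*}
  For each $J\in\cJ_n$, choose one preimage in $\overline J$ under $\sigma_J$ of each point of $b^{-k_n}\Z\cap[0,1]$. These times are deterministic, and their total number is at most $(b^{k_n}+1)/r_n$. We require $k_{n+1}$ to be so large that, with probability at least $1-2^{-n}$,
  \begin{equation}\label{eq:tail}
    |X^{>n}_t|<\delta_n\coloneqq\tfrac14(\ell_n/2)^H\lambda^{k_n}
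  \end{equation}
  at all these times. If this holds and the event $\Omega_{k_n}$ occurs for $Z^J$, then by the intermediate value theorem $X$ takes every value in $(y_J-\delta_n,y_J+\delta_n)$ at $A^{k_n}$ points of $J$. These points are $\ell_nb^{-k_n}$-separated, since $\sigma_J$ is non-decreasing and $(2/\ell_n)$-Lipschitz.

  For a fixed non-degenerate interval $I$ and large $n$, the probability that $\Omega_{k_n}$ fails for all $Z^J$ with $J\in\cJ_n$ and $J\subset I$ is at most $\exp(-c|I|2^{k_n})$. By the Borel--Cantelli lemma, almost surely \eqref{eq:tail} holds for all large $n$, and every interval with rational endpoints contains, for all large $n$, some $J\in\cJ_n$ for which $\Omega_{k_n}$ occurs.

  Fix such a path and a non-degenerate interval $I$. Let $O_n$ be the interior of the set of those $y$ for which $I\cap X^{-1}(\{y\})$ contains $A^{k_n}$ points that are $\ell_nb^{-k_n}$-separated. Applying the above to short subintervals of $I$, we see that $\bigcup_{n\ge n_0}O_n$ is open and dense in $X(I)$ for every $n_0$. Hence a comeagre set of $y\in X(I)$ belongs to infinitely many $O_n$, and for these $y$,
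  \begin{equation*}
    \udimm(I\cap X^{-1}(\{y\}))\ge\lim_{n\to\infty}\frac{k_n\log A}{-\log(\ell_nb^{-k_n})}=\Delta.
  \end{equation*}
  If $L_I$ were in $L^p$, then H\"older's inequality would give $\mu_I([y-w,y+w])\lesssim w^{1-1/p}$. Lemma~\ref{lem:level} would then give $\Delta\le1-H(1-1/p)$, contrary to \eqref{eq:delta}.
\end{proof}

\section{Discussion and an open question}\label{sec:discussion}

Theorem~\ref{thm:general} and Lemma~\ref{lem:level} show that a process of index $H$ which is nondeterministic of order $\theta$ almost surely satisfies
\begin{equation*}
  \sup_{y\in\R}\udimm(X^{-1}(\{y\}))\le\max\Bigl\{1-H,\frac1{1+\theta}\Bigr\}.
\end{equation*}
The value $\theta=1$ corresponds to the second moment bound of Theorem~\ref{thm:berman}, and $\theta\to\infty$ corresponds to local nondeterminism. The order obtained in Proposition~\ref{prop:order} depends only on $H$ and the constant $c_0$ in \eqref{eq:index}. By Theorem~\ref{thm:main}\eqref{it:main3}, for $H>\frac12$ it cannot be bounded away from $1$ independently of $c_0$.

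Our examples place large subsets of the curve $\Gamma$ on lines, which is the natural obstruction for $\theta$ close to $1$. For larger $\theta$ one would have to use subspaces of higher dimension, while keeping the intersections of $\Gamma$ with all smaller subspaces thin. We have not constructed such examples, so we do not know whether the continuity criterion is sharp for every order.

\begin{question}
  Let $\frac12<H<1$ and $1<\theta<H/(1-H)$. Is there a Gaussian process of index $H$ which is nondeterministic of order $\theta$ and whose local time is almost surely unbounded?
\end{question}

\end{document}
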